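# Universality of β-ensembles with continuous potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every β > 0 and every continuous confining potential, the one-dimensional log-gas converges to the Sine$_\beta$ process at almost every fixed energy at which the equilibrium density is positive. We also prove universality at a prescribed bulk point, hard edge or soft edge, assuming only the leading-order behaviour of the equilibrium density at that point. The soft edge requires in addition a mild Hölder condition. As a corollary, the Máté–Nevai–Totik asymptotics of Christoffel functions hold for every weight that is positive almost everywhere, with no Szegő condition.

## 1. Introduction

### 1.1 Setting

Fix $\beta>0$ and a closed interval $\Sigma\subset\mathbb R$, bounded or not. Consider the probability density
$$\frac1{Z_n}\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_{i=1}^n w(\lambda_i)\,e^{-\beta nV(\lambda_i)}\qquad\text{on }\Sigma^n .$$
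Our standing assumptions are:

- $V:\Sigma\to\mathbb R$ is continuous, and $\liminf_{|x|\to\infty}V(x)/\log|x|>1$ if $\Sigma$ is unbounded.
- $w>0$ almost everywhere, and $\int_\Sigma w^p(1+|x|)^{-M}dx<\infty$ for some $p>1$ and $M$.

For a measure $\sigma$, write $|\sigma|$ for its mass and $u_\sigma(z)=\int\log|z-t|\,d\sigma(t)$. The equilibrium measure $\mu$ minimizes $\int(2V-u_\mu)\,d\mu$ among probability measures on $\Sigma$. It has compact support. Put $u=u_\mu$. After adding a constant to $V$,
$$u\le V\ \text{ on }\Sigma,\qquad u=V\ \text{ on }\operatorname{supp}\mu. \tag{1}$$
This is [ST, Theorem I.1.3]. There are no exceptional points, because an interval minus a polar set is non-thin at every point of the interval. By the continuity principle, $u$ is continuous on $\mathbb C$. Hence so is $u_\sigma=u-u_{\mu-\sigma}$ whenever $0\le\sigma\le\mu$.

Let $\rho$ be the density of the absolutely continuous part of $\mu$.

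We use three classical limits:

- Sine$_\beta$ is the limit of the Gaussian ensemble ($V=x^2/4$, $w=1$) at $0$ [VV].
- Airy$_\beta$ is its limit at the left edge. The Tracy–Widom law TW$_\beta$ is the limit law of $n^{2/3}(-2-\lambda_{\min})$ in this ensemble [RRV].
- Bessel$_{\beta,\alpha}$, for $\alpha>-1$, is the limit at $0$ of the Laguerre ensemble ($\Sigma=[0,\infty)$, $V=x/2$, $w=x^\alpha$) [RR].

We dilate these processes so that the number of points in $[0,x]$ is asymptotic to $x$, $x^{3/2}$ and $x^{1/2}$ respectively. Convergence of point processes means convergence in law for the vague topology.

### 1.2 Results

**Theorem 1.** *For Lebesgue-almost every $E$ with $\rho(E)>0$,*
$$\sum_i\delta_{n\rho(E)(\lambda_i-E)}\longrightarrow \mathrm{Sine}_\beta .$$

There is no averaging in $E$, and convergence holds along the full sequence. Every compactly supported probability measure with continuous potential occurs as $\mu$. Thus $\mu$ may have a singular part, and its support may be a Cantor set.

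**Theorem 2.** *Suppose that $\mu$ is absolutely continuous near $E$ and that $w(E+t)=(w_0+o(1))|t|^\alpha$ as $t\to0$ with $E+t\in\Sigma$, where $w_0>0$. With $c_E>0$ and $\kappa$ as below, put*
$$L=(c_En)^{1/\kappa},\qquad X_n=\sum_i\delta_{L(\lambda_i-E)} .$$

*(a) **Bulk** ($\kappa=1$, $\alpha=0$). If $\rho(E+t)=c_E+o(1)$, then $X_n\to\mathrm{Sine}_\beta$.*

*(b) **Hard edge** ($\kappa=\frac12$, $\alpha>-1$). If $E=\min\Sigma$ and $\rho(E+t)\sim\frac12c_Et^{-1/2}$ as $t\downarrow0$, then $X_n\to\mathrm{Bessel}_{\beta,\alpha}$.*

*(c) **Soft edge** ($\kappa=\frac32$, $\alpha=0$). Let $E$ be interior to $\Sigma$. Suppose that*

- *$\rho=0$ just to the left of $E$, and $\rho(E+t)\sim\frac32c_Et^{1/2}$ as $t\downarrow0$;*
- *$V(E+t)=V(E)+vt+o(|t|^{3/2})$ for some $v$;*
- *$V$ is locally Hölder on $\Sigma$, with any exponent, and some negative power of $w$ is locally integrable.*

*Then $X_n\to\mathrm{Airy}_\beta$. If also $V>u$ on $\Sigma\cap(-\infty,E)$, then $(\frac32\pi c_En)^{2/3}(E-\lambda_{\min})\to\mathrm{TW}_\beta$.*

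Nothing is assumed about the number of cuts or about critical points away from $E$.

**Corollary 3.** *Let $p_j$ be the orthonormal polynomials for $we^{-2nV}$, and let $K_n(x,x)=\sum_{j<n}p_j(x)^2$. For almost every $E$ with $\rho(E)>0$,*
$$n^{-1}K_n(E,E)\,w(E)e^{-2nV(E)}\to\rho(E).$$
*Moreover, for every finite measure $\sigma$ on $[-1,1]$ with $\sigma'>0$ almost everywhere, the kernel of $\sigma$ satisfies*
$$\frac{K_n(x,x)}n\to\frac1{\pi\sigma'(x)\sqrt{1-x^2}}\qquad\text{for almost every }x\in[-1,1].$$

**Varying potentials.** The proof of Theorem 2 applies unchanged to $V=V_n$ if $c_E$ has a positive limit and the hypotheses hold uniformly in $n$. This refers to the local bounds, moduli of continuity, growth at infinity and asymptotics at $E$. In particular it applies to Vanlessen's weights $x^\alpha e^{-Q(x)}$. After rescaling, their potentials are polynomials with convergent coefficients. Their equilibrium densities are $\frac1{2\pi}\sqrt{(1-x)/x}\,h_n(x)$, with $h_n\to h>0$ [Va, §3.2]. So the three universality statements of [Va] hold, for the point processes, at every $\beta>0$.

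We obtain no rates of convergence, and we do not treat local statistics at critical points.

### 1.3 Previous results

Vanlessen [Va] proved bulk, soft-edge and hard-edge universality for Laguerre-type weights at $\beta=2$. The cases $\beta=1,4$ are in [DGKV].

For general $\beta$, bulk universality is due to Bourgade, Erdős and Yau [BEY1]. In [BEY2] they treat regular one-cut $C^4$ potentials, including the soft edge for $\beta\ge1$. Other approaches, covering fixed energy, all $\beta>0$ or several cuts, appear in [Sh, BFG, Be, KRV, LSY]. These works need several derivatives of $V$ and global structural assumptions on $\mu$. At the hard edge, the best result I know for general $\beta$ is that of Rider and Waters [RW]. It requires $\beta\ge1$ and a polynomial $V$ with $V(x^2)$ uniformly convex.

More recently, Bourgade and Huang [BH] gave characterizations of local limits by loop equations. Assiotis [As] and Chabredier–Leblé [CL] proved uniqueness theorems for the bulk DLR equations of [DHLM]. The latter work recovers universality for potentials for which a local law is already known.

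For $\beta=2$ and varying weights, Levin and Lubinsky proved bulk universality under local continuity assumptions [LL1], and universality in measure for rougher weights [LL2]. McLaughlin and Miller [MM] treat the soft edge with two Lipschitz derivatives. For a fixed measure, Eichinger, Lukić and Simanek [ELS] proved sine-kernel universality almost everywhere, at the implicit scale $K_n(x,x)$. The almost-everywhere asymptotics of that scale were known under a global or local Szegő condition [MNT, To1]; see also the problems in [Lu, §2].

To my knowledge, Theorem 1, Theorem 2(b),(c) and Corollary 3 are new even for $\beta=2$.

### 1.4 Method

The main step is a microscopic local law that needs no derivative of $V$ (Sections 3–5). An obstacle problem produces a barrier that neutralizes the irregular part of $\mu$. Lagrange interpolation then bounds the characteristic polynomial from both sides. Every limit is therefore a random entire function with prescribed growth whose zeros satisfy a Gibbs property. Section 6 shows that these two properties determine the law of the zeros.

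Several ingredients have antecedents. The barrier is a form of partial balayage. Discretizing potentials by quantiles is standard in weighted approximation [To2]. Resampling one particle by means of Lagrange polynomials was used for planar Coulomb gases by Ameur and Ameur–Romero [Am, AR]. Further credits are given in Section 6.

## 2. Microscopic coordinates

Constants $C,c>0$ do not depend on $n$, and $n$ is always large.

In Theorem 1 we set $\kappa=1$, $\alpha=0$, $c_E=\rho(E)$ and $w_0=w(E)>0$. We take $E$ to be an interior point of $\Sigma$, a Lebesgue point of $\rho$ and an $L^p$-Lebesgue point of $w$. We also require the singular part of $\mu$ to have derivative zero at $E$. One further null set is removed in Lemma 6. In Theorem 2(b) we decrease $p$ so that $\alpha p>-1$.

Write
$$\langle z\rangle=\sqrt{1+|z|^2},\qquad H(z)=\frac{\langle z\rangle^2}{|\operatorname{Im}z|}\ge2,\qquad k_\eta(t)=\tfrac12\log\Big(1+\frac{\eta^2}{t^2}\Big).$$
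In the upper half-plane $\mathbb C_+$ we have $H(z)=2\cosh d(z,i)$, where $d$ is the hyperbolic distance. Put $k=k_1$ and $\tilde k=e^{k/2}-1$. Both are integrable and $O(t^{-2})$ at infinity. We shall often use
$$u_\sigma(x+i\eta)-u_\sigma(x)=k_\eta*\sigma(x),\qquad e^{\frac12k*\sigma}\le1+\tilde k*\sigma\quad\text{if }|\sigma|\le1. \tag{2}$$
The second statement is Jensen's inequality.

Use the coordinate $x=L(\lambda-E)$. Let $\Sigma_n$ and $\nu_n$ be the images of $\Sigma$ and $n\mu$. Then
$$\nu_n([-R,R])\le CR^\kappa\quad(R>0),\qquad \nu_n\to\nu\ \text{ vaguely}. \tag{3}$$
Here $\nu$ is Lebesgue measure in the bulk, and $\nu=\kappa x^{\kappa-1}1_{x>0}\,dx$ at the edges. For a real affine function $\ell_n$, chosen below, put
$$U_n(z)=nu(E+z/L)-\operatorname{Re}\ell_n(z),\qquad Q_n(x)=nV(E+x/L)-\ell_n(x),$$
$$w_n(x)=L^\alpha w(E+x/L)/w_0,\qquad W_n=w_ne^{-\beta Q_n},$$
with $w_n=W_n=0$ off $\Sigma_n$. By (1), $U_n\le Q_n$, with equality on $\operatorname{supp}\nu_n$. The assumptions on $w$ give
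$$\int w_n^p\langle x\rangle^{-C}dx\le C. \tag{4}$$

Let $G(z)=\pi\operatorname{Im}z^\kappa$ on $\overline{\mathbb C_+}$, extended by $G(\bar z)=G(z)$. Let $W=x^\alpha1_{x>0}$ at the hard edge, and $W=1$ otherwise.

**Lemma 4.** *One can choose $\ell_n$ so that $U_n\to G$ locally uniformly off $\mathbb R$, $U_n(0)\to0$, and $W_n\to W$ in $L^1_{\rm loc}(\mathbb R)$. At the soft edge, also $U_n\to G$ and $Q_n\to0$ locally uniformly on $\mathbb R$.*

*Proof.* By (3) and $\kappa<2$,
$$\partial_yU_n(x+iy)=\int\frac{y\,d\nu_n(t)}{(x-t)^2+y^2}\longrightarrow\pi\kappa\operatorname{Re}(x+iy)^{\kappa-1}=\partial_yG$$
locally uniformly in $\mathbb C_+$. Choose $\ell_n$ so that the harmonic function $U_n-G$ and its $x$-derivative vanish at $i$. Then $U_n\to G$ locally uniformly off $\mathbb R$. Since $U_n(x)=U_n(x+i)-k*\nu_n(x)$, (3) also gives convergence at $0$ and in $L^1_{\rm loc}(\mathbb R)$. In all cases $w_n\to W$ in $L^p_{\rm loc}$.

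At the soft edge the densities of $\nu_n$ converge locally uniformly, so $U_n$ does too. By hypothesis, $Q_n$ is an affine function plus a locally uniform $o(1)$. On $(0,\infty)$ we have $Q_n=U_n\to0$ locally. Hence $Q_n\to0$ locally uniformly on $\mathbb R$.

In the other cases, $\operatorname{supp}\nu_n$ fills each bounded part of $\{W>0\}$ up to measure $o(1)$. So $Q_n\to0$ in measure there. Fix $q<\infty$. Any point has a short interval $I$ around it with $\nu_n(3I)\le1/(2\beta q)$ for large $n$. On $I$ we have $U_n\ge-C-k*(\nu_n|_{3I})$. By (2), $e^{-\beta Q_n}\le e^{-\beta U_n}$ is bounded in $L^q(I)$. Hölder's inequality and uniform integrability give $W_n\to W$. ∎

Define
$$\mathcal P_d=\{e^{-\ell_n}P:\deg P\le d\},\qquad \|f\|^\beta=\int|f|^\beta\langle x\rangle^{-2-\beta}W_n\,dx .$$
If $f\in\mathcal P_d$ has only real zeros, then $|f(x+iy)|$ increases with $|y|$.

Far from $E$ we need only crude estimates.

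**Lemma 5.** *There are $\eta_n=n^{-a}$, with $a>0$, and $1\le\mathcal E_n=o(n)$ such that*
$$U_n(x+i\eta_n)+2\log(1/\eta_n)\le Q_n(x)+\mathcal E_n\qquad(x\in\Sigma_n), \tag{5}$$
$$|f(x)|\le e^{Q_n(x)+\mathcal E_n}\|f\|\qquad(f\in\mathcal P_n,\ x\in\operatorname{supp}\nu_n). \tag{6}$$
*At the soft edge one can take $\mathcal E_n=O(\log n)$.*

*Proof.* For large $|\lambda|$ and $0<y\le1$, the growth assumption gives $u(\lambda+iy)\le V(\lambda)$. For bounded $\lambda$ and small $y$, take a segment $S\subset\Sigma$ of length $\sqrt y$ containing $\lambda$. Let $g_S$ be the Green function of $\mathbb C\setminus S$ with pole at infinity. The maximum principle gives $u\le\max_SV+g_S$. Thus
$$u(\lambda+iy)\le V(\lambda)+\operatorname{osc}_SV+Cy^{1/4}.$$
This proves (5), with $a$ large in the Hölder case.

For (6), take $\lambda\in S\subset\Sigma$ with $|S|=\delta$, and let $\deg P\le n$. By Remez's inequality, for $0<s\le\frac12$ we have $|P|\ge e^{-Cn\sqrt s}|P(\lambda)|$ on a set $A\subset S$ of measure at least $s\delta$. Hence
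$$|P(\lambda)|^\beta e^{-\beta nV(\lambda)}\int_Aw\le e^{\beta n(C\sqrt s+\operatorname{osc}_SV)}\int_S|P|^\beta e^{-\beta nV}w .$$
Passing to $\|f\|$ costs a power of $n$. Since $w>0$ almost everywhere, $\int_Aw\ge c(s,\delta)>0$. Letting $s,\delta\to0$ slowly gives (6). At the soft edge, take $s$ and $\delta$ to be large negative powers of $n$. There Hölder's inequality gives $\int_Aw\ge c|A|^C$. ∎

## 3. The barrier

Let $p'=p/(p-1)$ and $\Lambda=\max(1,2\beta p')$. In the next lemma, $\theta_n$ is the irregular part of $\nu_n$ near the origin, and $\sigma_n$ is a compensating charge.

**Lemma 6.** *In Theorem 2, and for almost every $E$ in Theorem 1, there are positive measures $\theta_n,\sigma_n$ with*
$$\theta_n+\sigma_n\le\nu_n,\qquad|\sigma_n|\ge\Lambda|\theta_n|,$$
*numbers $R_n$, and functions $B_n=\Lambda u_{\theta_n}-u_{\sigma_n}+\mathrm{const}$, with the following properties.*

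- **(B1)** *$B_n\le0$ on $\mathbb C$, $B_n(0)=0$, and $\sigma_n\to0$ vaguely.*
- **(B2)** *On $[-R_n-1,R_n+1]$, the measure $\nu_n-\theta_n$ has density at most $C|x|^{\kappa-1}$ and is carried by $\{w_n\ge c|x|^\alpha\}$.*
- **(B3)** *$B_n(z)/\Lambda+\mathcal E_n\le C\log\langle z\rangle$ whenever $|\operatorname{Re}z|\ge R_n$.*

By (B1) and (3), $B_n(i)\ge-\int k\,d\sigma_n\to0$. Harnack's inequality then gives
$$0\le-B_n(z)\le o(1)\,H(z). \tag{7}$$

*Proof.* We construct $\theta$, $\sigma$, $\delta>0$ and $b=\Lambda u_\theta-u_\sigma+\mathrm{const}$ in the original coordinate. Then $\theta_n,\sigma_n$ are the images of $n\theta,n\sigma$, and we set $B_n(z)=nb(E+z/L)$ and $R_n=\delta L$.

*Theorem 2(c).* Take $\theta=\sigma=0$, $b=0$ and $\delta$ small. Property (B3) holds because $\mathcal E_n=O(\log n)$.

*Theorem 2(a),(b).* Take $\theta=0$ and $\delta$ small. Average the arcsine measures of the intervals $\Sigma\cap[E-s,E+s]$ over $s\in[\delta/4,\delta/2]$, and call the result $\sigma^0$. Its density is at most $C|\lambda-E|^{\kappa-1}$, so $\sigma^0\le C\mu$. The corresponding average $g^0=u_{\sigma^0}+\mathrm{const}$ of Green functions is nonnegative and vanishes at $E$. It is at least $c$ when $|\operatorname{Re}z-E|\ge\delta$. Take $\sigma=\varepsilon_n\sigma^0$ and $b=-\varepsilon_ng^0$, where $\varepsilon_n\to0$ and $n\varepsilon_n/\mathcal E_n\to\infty$.

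*Theorem 1.* Fix an integer $A\ge1$. Let $\Gamma$ be the set $\{A^{-1}\le\rho\le A,\ w\ge A^{-1}\}$, minus a null set carrying the singular part of $\mu$. It suffices to treat almost every $E\in\Gamma$.

For $0<\varepsilon<1/(4A)$, call $E$ *$\varepsilon$-good* if there are $\theta,\sigma,b,\delta$ with $\theta+\sigma\le\mu$ and $|\sigma|\ge\Lambda|\theta|$ such that:

1. $b\le0$, $b(E)=0$, and $\sup\{b(z):|\operatorname{Re}z-E|\ge\delta\}<0$;
2. $\mu-\theta=\mu|_\Gamma$ on $[E-2\delta,E+2\delta]$;
3. $\sigma$ has derivative at most $\varepsilon$ at $E$.

For such data, (B2) and (B3) hold for large $n$, with constants independent of $\varepsilon$. So if $E$ is $\varepsilon$-good along a sequence $\varepsilon\to0$, we obtain the lemma by letting $\varepsilon$ decrease slowly with $n$. It remains to show that, for fixed $\varepsilon$, almost every point of $\Gamma$ is $\varepsilon$-good.

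For almost every $E_0\in\Gamma$, all sufficiently short closed intervals $J$ centred at $E_0$ satisfy
$$|J\setminus\Gamma|\le\varepsilon|J|,\qquad\Lambda\mu(5J\setminus\Gamma)\le\varepsilon^2|J| .$$
Put $\mu_0=\mu|_{J\cap\Gamma}$ and $\theta=\mu|_{5J\setminus\Gamma}$. Let $\tau$ be the equilibrium measure on $J$ of mass $|\mu_0|-2\varepsilon^2|J|>0$ in the continuous external field $u_{\mu_0}-\Lambda u_\theta$. By (1) for this problem, the continuous function
$$b=u_\tau+\Lambda u_\theta-u_{\mu_0}+\mathrm{const}$$
is nonpositive on $J$ and vanishes on $\operatorname{supp}\tau$. It is subharmonic off $J$ and tends to $-\infty$ at infinity. Hence $b<0$ off $J$.

We claim that $\tau\le\mu_0$. Let $I_s=[x-s,x+s]$. For $\tau$-almost every $x$, the limit $D(x)=\lim_{s\to0}\mu_0(I_s)/\tau(I_s)$ exists, and $D\tau\le\mu_0$. Suppose $x\in\operatorname{supp}\tau$ and $D(x)<1$. Then the mean of $b$ over a small circle of radius $r$ about $x$ equals
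$$\int_0^r(\tau+\Lambda\theta-\mu_0)(I_s)\,\frac{ds}s>0 .$$
This contradicts $b\le0$, and the claim follows.

Thus $\sigma=\mu_0-\tau$ is a positive measure of mass $2\varepsilon^2|J|\ge\Lambda|\theta|$. Its density exceeds $\varepsilon$ on a set of measure at most $2\varepsilon|J|$. At almost every other point $E$ of $J\cap\Gamma$, the derivative of $\sigma$ is at most $\varepsilon$ and that of $\tau$ is at least $A^{-1}-\varepsilon>0$. In particular $E\in\operatorname{supp}\tau$, so $b(E)=0$. Such points are $\varepsilon$-good with $\delta=|J|$.

So the set of points of $\Gamma$ that are not $\varepsilon$-good has upper outer density at most $3\varepsilon<1$ at almost every point of $\Gamma$. By Lebesgue's density theorem it is null. ∎

## 4. Two interpolation estimates

Let $\xi$ be a nonatomic measure of compact support in $\mathbb R$, and let $t\in(0,1)$. Its *nodes* $q_1<q_2<\cdots$ are the first points at which its distribution function reaches those levels $t,t+1,\dots$ that are below $|\xi|$. They lie in $\operatorname{supp}\xi$, and for $F\ge0$,
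$$\int_0^1\sum_jF(q_j)\,dt=\int F\,d\xi. \tag{8}$$
Let $S$ be the positive multiple of $\prod_j(z-q_j)$ for which $\log|S(i)|=u_\xi(i)$.

**Lemma 7.** *For $z\notin\mathbb R$, $x\in\mathbb R$ and $0<\eta\le1$,*
$$\big|\log|S(z)|-u_\xi(z)\big|\le2\log H(z), \tag{9}$$
$$|S'(q_j)|\ge H(q_j+i)^{-2}e^{u_\xi(q_j)}, \tag{10}$$
$$k_\eta*\xi(x)\le\sum_jk_\eta(x-q_j)+2\log\big(1+\tilde k*\xi(x)\big). \tag{11}$$

*Proof.* The distribution functions of $\xi$ and $\sum\delta_{q_j}$ differ by at most $1$. Integrating by parts, the left side of (9) is at most the total variation of $\psi(y)=\log(|z-y|/|i-y|)$. The function $e^{2\psi(\tan\phi)}$ is a trigonometric polynomial of degree one in $2\phi$. So the variation equals $2(\sup\psi-\inf\psi)$. Since $|\operatorname{Im}z|/\langle z\rangle\le e^\psi\le\langle z\rangle$, (9) follows.

Next,
$$|S'(q_j)|=|S(q_j+i)|\exp\Big(-\sum_{l\ne j}k(q_j-q_l)\Big).$$
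Compare the term for $q_l$ with the integral over the adjacent cell of mass one on the side of $q_j$. This bounds the sum by $k*\xi(q_j)$. Now (2) and (9) give (10).

For (11), we may assume that $x$ is not a node. Each component of $\mathbb R\setminus\{q_j\}$ has mass at most one. On a component not containing $x$, bound $k_\eta(x-\cdot)$ by its value at the endpoint nearest to $x$. On the component containing $x$, use $k_\eta\le k$ and (2). ∎

Below, $S$ is multiplied by $e^{-\ell_n}$ and a constant, and $u_\xi$ is changed by the corresponding affine function. This does not affect Lemma 7.

**Proposition 8.** *Every $f\in\mathcal P_n$ satisfies*
$$|f(z)|\le\|f\|\,H(z)^Ce^{U_n(z)-B_n(z)}\qquad(z\notin\mathbb R).$$

*Proof.* Let $\|f\|=1$ and $\xi=\nu_n-\theta_n+\sigma_n/\Lambda$. Then $|\xi|\ge n$ and $0\le\xi\le2(\nu_n-\theta_n)$. The normalized potential of $\xi$ is $U^+=U_n-B_n/\Lambda\ge U_n$. We first choose $t$ so that
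$$|f(q_j)|\le C\langle q_j\rangle^Ce^{U^+(q_j)}\qquad\text{for all }j. \tag{12}$$
Recall that $Q_n=U_n$ at the nodes. For $|q_j|\ge R_n$, (12) follows from (6) and (B3).

On $[-R_n,R_n]$, (B2) bounds the density of $\xi$ by $C|x|^{\kappa-1-\alpha s}w_n^s$ for any fixed $s\in(0,1)$. Choose $s$ so small that $(\kappa-1-\alpha s)/(1-s)>-1$. Hölder's inequality gives
$$\int_{-R_n}^{R_n}\big(|f|^\beta e^{-\beta Q_n}\big)^s\langle x\rangle^{-C}d\xi\le C\|f\|^{\beta s}.$$
By (8), some $t$ satisfies (12).

Fix a large integer $m$. By Lemma 4, $|f|\le C$ on a subset of $[1,2]$ of measure at least $\frac12$. The number of nodes in $[0,3]$ is bounded. So we can choose $t_1,\dots,t_m$ in that subset, at distance at least $c$ from each other and from all nodes. Put $S_1=S\prod_l(z-t_l)$. It has more than $n$ zeros, so $f/S_1$ is a rational function vanishing at infinity.

By (10) and (12), its residue at $q_j$ is $O(\langle q_j\rangle^{-2})$ if $m$ is large enough. Its residue at $t_l$ is bounded, because
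$$|S(t_l)|=|S(t_l+i)|\,e^{-\sum_jk(t_l-q_j)}\ge c .$$
By (3), $\sum_j\langle q_j\rangle^{-2}\le C$. The partial fraction expansion therefore gives $|f(z)|\le C|S_1(z)|/|\operatorname{Im}z|$. Now apply (9). ∎

**Proposition 9.** *There is $r\in\mathcal P_{n-1}$ such that*
$$\int|r|^\beta\langle x\rangle^{3\beta}W_n\,dx\le C,\qquad|r(z)|\ge H(z)^{-C}e^{U_n(z)+B_n(z)}\quad(z\notin\mathbb R).$$

*Proof.* Take $\xi=\nu_n+\Lambda\theta_n-\sigma_n$ and $t=\frac12$. Then $|\xi|\le n$ and $\Lambda\theta_n\le\xi\le(1+\Lambda)\nu_n$. The normalized potential is $U_n+B_n$, and $S\in\mathcal P_n$. We claim that on $\Sigma_n$,
$$|S(x)|^\beta e^{-\beta Q_n(x)}\le C\langle x\rangle^C\big(1+\tilde k*\xi(x)\big)^{1/p'}. \tag{13}$$
For $|x|\ge R_n$, this follows from $|S(x)|\le|S(x+i\eta_n)|$, (9), (5) and (B3).

For $|x|\le R_n$, with $x$ not a node, put $\eta=1/\langle x\rangle$. By (2), (9) and $B_n\le0$,
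$$\log|S(x)|\le U_n(x)+2\log H(x+i\eta)+k_\eta*\nu_n(x)-\sum_jk_\eta(x-q_j).$$
We have $k_\eta*(\nu_n-\theta_n)(x)\le C$. Indeed, inside $[-R_n-1,R_n+1]$ we use (B2) and $\int k_\eta(x-y)|y|^{\kappa-1}dy\le C$. Outside that interval we use $k_\eta(x-y)\le C\langle y\rangle^{-2}$ and (3). Also, $\theta_n\le\xi/\Lambda$ and (11) give
$$k_\eta*\theta_n(x)\le\sum_jk_\eta(x-q_j)+\frac2\Lambda\log\big(1+\tilde k*\xi(x)\big).$$
Since $U_n\le Q_n$ and $2\beta/\Lambda\le1/p'$, (13) follows.

Now $\int\langle x\rangle^{-2}\,\tilde k*\xi\,dx\le C\int\langle y\rangle^{-2}d\xi\le C$. By (13), (4) and Hölder's inequality,
$$\int|S|^\beta\langle x\rangle^{-C}W_n\,dx\le C .$$

Fix a large $m$. Since $\xi\ge\nu_n-\sigma_n\to\nu$, a fixed interval $[-R,R]$ contains $m$ nodes. Let $r$ be $S$ divided by the corresponding $m$ linear factors. For $|x|\ge R+1$ this gains a factor $C\langle x\rangle^{-m}$.

The functions $S$ are locally bounded, by (9) and monotonicity in $|\operatorname{Im}z|$. So $r$ is bounded on $|z|\le R+1$ by the maximum principle. This proves the integral bound. The lower bound follows from (9). ∎

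## 5. The local law and the limit points

Let $x_i=L(\lambda_i-E)$. Let $f_n$ be the positive multiple of $e^{-\ell_n(z)}\prod_i(z-x_i)$ with $\|f_n\|=1$.

**Proposition 10 (local law).** *There is a tight sequence of random variables $T_n$ such that*
$$\big|\log|f_n(z)|-U_n(z)\big|\le T_n\log H(z)-B_n(z)\qquad\text{for all }z\notin\mathbb R. \tag{14}$$

*Proof.* The upper bound is Proposition 8. For the lower bound, put $N=1+\sum_j\langle x_j\rangle^{-2}$. We claim that for every deterministic function $\gamma\ge0$,
$$\mathbb E\Big[\frac1N\sum_i\frac{\gamma(x_i)}{\langle x_i\rangle^\beta|f_n'(x_i)|^\beta}\Big]\le\int\gamma W_n\,dx. \tag{15}$$

Put $F_i=f_n/(z-x_i)$ and $N_i=N-\langle x_i\rangle^{-2}$. Given the other particles, $x_i$ has density $\phi_i$ proportional to $|F_i|^\beta W_n$. Neither $\phi_i$ nor $N_i$ depends on $x_i$. Since $|x-x_i|\le\langle x\rangle\langle x_i\rangle$,
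$$Y_i:=\frac{\gamma(x_i)W_n(x_i)}{\phi_i(x_i)}\int\frac{\phi_i\,dx}{\langle x\rangle^2}=\frac{\gamma(x_i)}{|f_n'(x_i)|^\beta}\int\frac{|F_i|^\beta W_n\,dx}{\langle x\rangle^2}\ge\frac{\gamma(x_i)}{\langle x_i\rangle^\beta|f_n'(x_i)|^\beta}.$$
Conditioning on the other particles gives
$$\mathbb E[Y_i/N_i]=\mathbb E[\langle x_i\rangle^{-2}/N_i]\int\gamma W_n\,dx .$$
Sum over $i$ and use $N-1\le N_i\le N$. This proves (15).

Take $\gamma=|r|^\beta\langle x\rangle^{3\beta}$, with $r$ from Proposition 9. There is then a random variable $Y$ with $\mathbb EY\le C$ such that
$$|r(x_i)/f_n'(x_i)|\le(YN)^{1/\beta}\langle x_i\rangle^{-2}\qquad\text{for all }i .$$
Lagrange interpolation at the particles gives
$$\Big|\frac{r(z)}{f_n(z)}\Big|=\Big|\sum_i\frac{r(x_i)}{f_n'(x_i)(z-x_i)}\Big|\le\frac{Y^{1/\beta}N^{1+1/\beta}}{|\operatorname{Im}z|}. \tag{16}$$
On the other hand,
$$\log\Big|\frac{f_n(2i)}{f_n(i)}\Big|=\frac12\sum_j\log\big(1+3\langle x_j\rangle^{-2}\big)\ge c(N-1).$$
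Bound $|f_n(2i)|$ above by Proposition 8, and $|f_n(i)|$ below by (16). This gives $N\le C+C\log(1+Y)+C\log N$. So $N$ is tight, and (16) and Proposition 9 finish the proof. ∎

**Lemma 11.** *At the soft edge there is $\delta>0$ such that*
$$\lim_{R\to\infty}\limsup_{n\to\infty}\mathbb P\big(\text{some }x_i\in[-\delta L,-R]\big)=0 .$$
*If $V>u$ on $\Sigma\cap(-\infty,E)$, the same holds with $(-\infty,-R]$ in place of $[-\delta L,-R]$.*

*Proof.* Choose $\delta$ with $\mu([E-2\delta,E])=0$. For $x\in[-\delta L,0]$ we have $k*\nu_n(x)\le\int k(y/2)\,d\nu_n(y)\le C$. So for particles in this interval, Proposition 8 with $B_n=0$ gives
$$|f_n'(x_j)|\le|f_n(x_j+i)|\le C\langle x_j\rangle^Ce^{U_n(x_j)}.$$
Apply (15) with $\gamma=e^{\beta Q_n}\langle x\rangle^{-C}$, using (4). We obtain a tight sequence $T_n'$ such that all these particles satisfy
$$(Q_n-U_n)(x_j)\le T_n'\log(2+|x_j|). \tag{17}$$

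By Lemma 4, $Q_n-U_n\to\pi|x|^{3/2}$ for $x<0$. That lemma is deterministic and holds along any sequence of scales $L\to\infty$. Hence $(V-u)(E-t)\ge ct^{3/2}$ for small $t>0$. After decreasing $\delta$, the left side of (17) is at least $c|x_j|^{3/2}$. This proves the first claim.

Under the additional hypothesis, $E=\min\operatorname{supp}\mu$, so (17) holds for all $x_j\le0$. For $\lambda\le E-\delta$ we have $n(V-u)(\lambda)\ge cn\log(2+|\lambda|)$. So (17) excludes such particles with probability tending to one. ∎

Call a random real entire function $f$ **admissible** if it has the following two properties.

**(T) Growth.** Almost surely, $f$ has order less than $2$ and only real zeros, and for some finite random $T$,
$$\big|\log|f|-G\big|\le T\log H\quad\text{off }\mathbb R .$$
At the edges, the zeros are also bounded below.

**(G) Gibbs property.** Let $I$ be a bounded interval. Let $f^I$ be $f$ divided by the linear factors of its zeros in $I$, considered up to a constant multiple. Given $f^I$ and the number $m$ of zeros in $I$, these zeros have density on $I^m$ proportional to
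$$\prod_{i<j}|x_i-x_j|^\beta\prod_i|f^I(x_i)|^\beta W(x_i). \tag{18}$$

**Proposition 12.** *Every subsequence of $X_n$ has a further subsequence converging to the zero process of an admissible function.*

*Proof.* The $f_n$ are locally bounded, by Proposition 8, (7) and monotonicity in $|\operatorname{Im}z|$. By Montel's and Skorokhod's theorems, we may assume along a subsequence that $(f_n,T_n)\to(f,T)$ almost surely. Property (T) follows from (14), (7), Lemmas 4 and 11, and the same monotonicity. The zeros converge by Hurwitz's theorem.

Each $f_n$ satisfies (G) with $W_n$ in place of $W$. Let $I=(-R,R)$, where $\pm R$ are almost surely not zeros of $f$. This excludes only countably many $R$. Then the zeros in $I$, their number, and $f_n^I/f_n^I(i)$ all converge. Since $W_n\to W$ in $L^1(I)$, the normalized conditional densities converge in $L^1$. Testing against bounded continuous functions gives (G) for these intervals. Further conditioning gives it for all subintervals. ∎

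## 6. Uniqueness

Let $f$ be admissible. Its zeros are simple by (G), and it has a Hadamard product of genus at most one.

Fix $a\in\mathbb R$ and let $x_1<x_2<\cdots$ be the zeros to the right of $a$. There are infinitely many, by Lemma 13 below. Put $f_{[m]}=f/\prod_{j\le m}(z-x_j)$, up to a constant multiple. Apply (G) on $(a,R)$, condition on all zeros there except the first $m$, and let $R\to\infty$. This gives:

**(G′)** Given $f_{[m]}$, the vector $(x_1,\dots,x_m)$ has density proportional to (18), with $f_{[m]}$ in place of $f^I$, on $\{a<x_1<\dots<x_m<x_{m+1}\}$.

Let $\varphi_f$ be a continuous branch of $-\arg f$ in $\mathbb C_+$. Its boundary values form a step function that jumps by $\pi$ at each zero.

**Lemma 13.** *Almost surely, $\varphi_f(z)=\pi\operatorname{Re}z^\kappa+O(\log^2(2+|z|))$ on $\mathbb C_+$, with a finite random constant.*

*Proof.* Put $h=\log f+i\pi z^\kappa$. By (T), $|\operatorname{Re}h|\le T\log H$. The gradient estimate for harmonic functions gives $|h'(z)|\le CT\log H(z)/\operatorname{Im}z$. Integrating along the hyperbolic geodesic from $i$ gives $\operatorname{Im}h=O(\log^2H)$. This proves the claim for $z=x+iy$ with $y\ge\eta:=1/\langle x\rangle$.

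For $y<\eta$, put $F=f'/f$ and $d_j=x-x_j$, where $x_j$ now runs over all zeros. The Hadamard product gives
$$\int_0^\eta\big|\operatorname{Re}F(x+is)-\operatorname{Re}F(x+i\eta)\big|\,ds\le\sum_j\int_0^\infty\frac{|d_j|\,\eta^2\,ds}{(d_j^2+s^2)(d_j^2+\eta^2)}\le\frac\pi2\,\eta\,|\operatorname{Im}F(x+i\eta)| .$$
Since $\partial_y\varphi_f=-\operatorname{Re}F$, it follows that
$$|\varphi_f(x+iy)-\varphi_f(x+i\eta)|\le3\eta|F(x+i\eta)|=O(\log(2+|x|)).$$
The function $\operatorname{Re}z^\kappa$ changes by $O(1)$ on this segment. ∎

### 6.1 The edges

We use the continuous form of Holley's inequality [KR]. Suppose two probability densities on $\mathbb R^m$ satisfy
$$\mathsf p(x)\,\mathsf q(y)\le\mathsf p(x\wedge y)\,\mathsf q(x\vee y)\qquad\text{for all }x,y. \tag{19}$$
Then $\int\chi\,\mathsf p\le\int\chi\,\mathsf q$ for every bounded, coordinatewise increasing $\chi$.

**Proposition 14.** *For $\kappa=\frac12$ or $\kappa=\frac32$, the zeros of any two admissible functions have the same law.*

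*Proof.* Let $f,\tilde f$ be independent and admissible, and let $\varepsilon>0$. Put $g(z)=\tilde f(z-\varepsilon)$ at the soft edge and $g(z)=\tilde f(z/(1+\varepsilon))$ at the hard edge. Then $g$ satisfies (G) with the same $W$. In both cases Lemma 13 gives
$$\varphi_f(z)-\varphi_g(z)=c_\varepsilon\operatorname{Re}z^{1/2}+O(\log^2(2+|z|)),\qquad c_\varepsilon>0. \tag{20}$$
Let $x_j$ and $y_j$ be the ordered zeros of $f$ and $g$. The boundary values in (20) tend to $+\infty$ along the positive axis. Hence $x_j\le y_j$ for all large $j$.

Let $\Omega$ be the event that neither function has a zero in $(-\infty,a]$ and that $x_j\le y_j$ for all $j>m$. It is determined by $f_{[m]}$ and $g_{[m]}$. Its probability tends to one as $a\to-\infty$ and $m\to\infty$.

On $\Omega$, let $D$ be the branch of $\arg(g_{[m]}/f_{[m]})$ that vanishes on $(-\infty,x_{m+1})$. Its boundary values are nonnegative, and $|D|=O(1+|z|^{1/2})$ by (20). The Phragmén–Lindelöf principle gives $D\ge0$ in $\mathbb C_+$. By the Cauchy–Riemann equations,
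$$\frac{d}{dx}\log\Big|\frac{g_{[m]}}{f_{[m]}}\Big|=\partial_yD\ge0\qquad\text{on }(-\infty,x_{m+1}).$$

Let $\mathsf p,\mathsf q$ be the conditional densities from (G′). The last inequality, together with $x_{m+1}\le y_{m+1}$, shows that their one-particle factors satisfy (19). Each pair factor $(x_j-x_i)_+^\beta$, with $i<j$, also satisfies (19). Indeed, passing to $x\wedge y$ and $x\vee y$ replaces the two differences by two numbers that lie between them and have the same sum.

So Holley's inequality applies on $\Omega$. For bounded continuous increasing $\chi$ on $\mathbb R^l$ and $m\ge l$,
$$\mathbb E\chi(x_1,\dots,x_l)\le\mathbb E\chi(y_1,\dots,y_l)+2\|\chi\|_\infty\mathbb P(\Omega^c).$$
Let $a\to-\infty$ and $m\to\infty$, and then $\varepsilon\to0$. Exchanging $f$ and $\tilde f$ gives equality of the expectations for their zeros. Such test functions determine the law. ∎

### 6.2 The bulk

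The next proposition is close to the uniqueness theorems of [As, CL]. Those assume an energy or variance bound, whereas (T) is an almost sure bound, so we give a direct proof. Step 1 is the Fröhlich–Pfister argument [FP], used for log-gases in [AS, CL]. Step 2 uses convexity in the gaps, as do [BEY1, EHL, As].

**Proposition 15.** *For $\kappa=1$, the zeros of any two admissible functions have the same law.*

*Proof.* For $0\le\chi\in C^1_c(\mathbb R)$ and a configuration $X$, put $\Phi(X)=\exp(-\sum_{x\in X}\chi(x))$. The expectations of these functionals determine the law of $X$.

**Step 1: the zero set $X$ of an admissible $f$ is stationary.**

Let $\psi(x)=\min\{1,(2-\log|x|/\log R)_+\}$. It equals $1$ on $[-R,R]$ and vanishes outside $I=(-R^2,R^2)$. Let $\psi[x,y]$ be its divided difference, with $\psi[x,x]=\psi'(x)$. Put
$$\mathcal D_R=\sum_{x,y\in X}\psi[x,y]^2 .$$
Suppose $s=\max(|x|,R)\le s'=\max(|y|,R)$. Then $|\psi[x,y]|\le Cs^{-1/4}s'^{-3/4}/\log R$, and it vanishes if $s>R^2$. By Lemma 13, $X$ has $O(s)$ points in $[-s,s]$ for $s\ge1$. Summing first over $y$ and then over $x$ gives $\mathcal D_R=O(1/\log R)$ almost surely.

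Fix $t$. For large $R$, the maps $\tau_\pm(x)=x\pm t\psi(x)$ are increasing bi-Lipschitz bijections of $I$. Let $\mathsf p$ be the conditional density (18), and put
$$\mathsf p_\pm(x)=\mathsf p(\tau_\pm x_1,\dots,\tau_\pm x_m)\prod_i\tau_\pm'(x_i).$$
The exponential factors in the Hadamard product cancel in $\mathsf p_+\mathsf p_-/\mathsf p^2$. Therefore
$$\frac{\mathsf p_+\mathsf p_-}{\mathsf p^2}=\prod_{\{x,y\}\subset X,\ x\ne y}\big(1-t^2\psi[x,y]^2\big)^\beta\prod_{x\in X}\big(1-t^2\psi'(x)^2\big)\ge e^{-2C\mathcal D_R}.$$
So $\mathsf p_++\mathsf p_-\ge2\mathsf p\,e^{-C\mathcal D_R}$. Integrate against $\Phi$ and change variables. For large $R$ this gives
$$\mathbb E\Phi(X-t)+\mathbb E\Phi(X+t)\ge2\,\mathbb E\big[\Phi(X)e^{-C\mathcal D_R}\big].$$
Let $R\to\infty$. The same argument applies to $1-\Phi$ and to translates of $\Phi$. Hence $t\mapsto\mathbb E\Phi(X+t)$ has vanishing second differences. It is bounded, so it is constant.

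**Step 2: comparison.**

Let $f,\tilde f$ be independent and admissible, with zero sets $X,\tilde X$ and positive zeros $x_j,\tilde x_j$. By Lemma 13, both sequences are $j+O(\log^2(2+j))$. For large $m$ put
$$M=\log^3m,\qquad b=x_{m+1},\qquad\vartheta=x_{m+1}/\tilde x_{m+1},\qquad g(z)=\tilde f(z/\vartheta),\qquad y_j=\vartheta\tilde x_j .$$
Then $\vartheta=1+O(m^{-1}\log^2m)$.

Condition on $f_{[m]}$ and $\tilde f_{[m]}$. By (G′), the vectors $(x_j)_{j\le m}$ and $(y_j)_{j\le m}$ have densities $\mathsf p,\mathsf q$ on the same simplex $\{0<s_1<\dots<s_m<b\}$. Their ratio is
$$\mathsf q/\mathsf p\propto\exp\Big(\beta\sum_jv(s_j)\Big),\qquad v=\log|g_{[m]}/f_{[m]}| .$$

*The ratio varies little on a typical set.* On $\{|z|\le2m\}\cap\mathbb C_+$, Lemma 13 gives $\varphi_f-\varphi_g=O(\log^2m)$. The argument of $\prod_{j\le m}(z-x_j)/(z-y_j)$ obeys the same bound, since it is the Poisson integral of $\pi$ times a difference of counting functions. Hence $\arg(g_{[m]}/f_{[m]})=O(\log^2m)$ there. This argument is constant on $(0,b)$. By reflection and the gradient estimate, almost surely for large $m$,
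$$|v'(s)|\le\frac M{\min(s,b-s)}\quad(0<s<b),\qquad b\le2m. \tag{21}$$

Let $A$ be the convex subset of the simplex defined by
$$|s_j-j|\le M\ \text{ for all }j,\qquad s_1\ge m^{-2},\qquad s_m\le b-m^{-2}.$$
We claim that $\mathsf p(A),\mathsf q(A)\to1$ in probability along a subsequence of $m$. Only the last constraint needs comment. By stationarity and the ergodic theorem, $X$ has intensity one. Since $X$ is simple, the intensity of points followed by a gap smaller than $\delta$ tends to zero with $\delta$. Therefore
$$\sum_{m=l}^{2l}\mathbb P(x_{m+1}-x_m<1/m)=o(l).$$
The same holds for $\tilde X$, which proves the claim. We work along this subsequence and on the event (21).

The counting functions of two configurations in $A$ differ by at most $CM$, and they agree outside $[m^{-2},b-m^{-2}]$. By (21), $\sum_jv(s_j)$ oscillates on $A$ by at most $CM^2\log m\le M^3$. Hence for $S'\subset A$,
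$$\mathsf p(S')/\mathsf p(A)\ge e^{-\beta M^3}\,\mathsf q(S'). \tag{22}$$

*Sets of positive probability contain configurations with similar gaps.* For $s,s'\in A$ with gaps $d_j=s_{j+1}-s_j$ and $d_j'=s'_{j+1}-s'_j$, put
$$\Delta(s,s')=\sum_{j<m}\log\frac{d_j+d_j'}{2\sqrt{d_jd_j'}}\ge\frac c{M^2}\sum_{j<m}(d_j-d_j')^2 .$$
The inequality holds because all gaps are at most $3M$. The function $\log|f_{[m]}|$ is concave on $(0,b)$, so every factor of $\mathsf p$ is log-concave. Keeping the gain from adjacent pairs,
$$\mathsf p\big(\tfrac{s+s'}2\big)\ge e^{\beta\Delta(s,s')}\sqrt{\mathsf p(s)\,\mathsf p(s')} .$$
For $S,S'\subset A$, the Prékopa–Leindler inequality now gives
$$\mathsf p(A)\ge\exp\Big(\beta\inf_{S\times S'}\Delta\Big)\sqrt{\mathsf p(S)\,\mathsf p(S')} .$$
Suppose $\mathsf p(S)$ and $\mathsf q(S')$ are bounded below by a fixed positive constant. Then (22) gives $\inf\Delta<M^3$ for large $m$. By Cauchy–Schwarz, some $s\in S$ and $s'\in S'$ satisfy
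$$\sum_j|d_j-d_j'|\le Cm^{1/2}M^{5/2}. \tag{23}$$

*Conclusion.* Define
$$F(s)=\frac1m\int_{\mathbb R}\Big(1-e^{-\sum_{j\le m}\chi(s_j-t)}\Big)dt,\qquad0\le F\le\int\chi .$$
It depends only on the gaps. On the convex set of ordered configurations with $|s_j-j|\le M$, its derivative in any one gap is at most $CM/m$ in absolute value. To see this, write the exponential as $h_1(t)h_2(t)$, separating the points to the left and right of that gap. The derivative is
$$\frac1m\int h_1h_2'\,dt=\frac1m\int(h_1-1)h_2'\,dt .$$
The last integrand is $O(M)$ and is supported in an interval of bounded length.

Thus (23) implies $F(s)-F(s')=o(1)$. The same bound gives $F(y)-F(\tilde x)\to0$ almost surely.

Let $F_{\mathsf p},F_{\mathsf q}$ be the conditional means of $F$, and fix $\delta>0$. Take
$$S=A\cap\{F\ge F_{\mathsf p}-\delta\},\qquad S'=A\cap\{F\le F_{\mathsf q}+\delta\}.$$
Since $F$ is bounded, $\mathsf p(S),\mathsf q(S')\ge c(\delta)$ with probability tending to one. Then $F_{\mathsf p}-F_{\mathsf q}\le2\delta+o(1)$. Taking expectations gives $\limsup\,(\mathbb EF(x)-\mathbb EF(\tilde x))\le0$.

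Finally, $F(x)=m^{-1}\int_0^m(1-\Phi(X-t))\,dt+o(1)$ almost surely. By Step 1 and bounded convergence, $\mathbb EF(x)\to1-\mathbb E\Phi(X)$, and likewise for $\tilde X$. Hence $\mathbb E\Phi(X)\ge\mathbb E\Phi(\tilde X)$. By symmetry they are equal. ∎

## 7. Proofs of the main results

**Theorems 1 and 2.** By Propositions 12, 14 and 15, $X_n$ converges to a law that depends only on $\beta$, $\kappa$ and $\alpha$. The Gaussian ensemble satisfies hypothesis (a) at $0$ and hypothesis (c) at $-2$. The Laguerre ensemble satisfies (b) at $0$. So the three laws are Sine$_\beta$, Airy$_\beta$ and Bessel$_{\beta,\alpha}$. Lemma 13 confirms their normalization.

Under the additional hypothesis in (c), Lemma 11 shows that $L(\lambda_{\min}-E)$ converges to the smallest point of the limit. The Gaussian ensemble has $c_E=2/(3\pi)$, which gives the stated Tracy–Widom scaling. ∎

**Corollary 3.** Let $\beta=2$ and let $E$ be as in the proof of Theorem 1. Put $\mathcal K_n(z)=\sum_je_j(z)^2$, where $(e_j)$ is a real orthonormal basis of $\mathcal P_{n-1}$ in $L^2(W_n)$. The process $X_n$ is determinantal, with intensity $\mathcal K_nW_n$.

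Since $\|f\|\le\|f\|_{L^2(W_n)}$, Proposition 8 applies to the unit ball of this space. The function $\log H$ is locally integrable in the plane. So the sub-mean-value inequality for $\log|f|$ shows that the unit ball is locally bounded on $\mathbb C$, uniformly in $n$. Hence $(\mathcal K_n)$ is a normal family.

The number of points of $X_n$ in a bounded interval has bounded mean, and its variance is at most its mean. By Theorem 1 and uniform integrability, $\mathcal K_nW_n\,dx\to dx$ vaguely. Since $W_n\to1$ in $L^1_{\rm loc}$, we get $\mathcal K_n\to1$ locally uniformly. Now
$$\mathcal K_n(0)=\frac{K_n(E,E)\,w(E)e^{-2nV(E)}}{n\rho(E)}\,e^{2U_n(0)},$$
and $U_n(0)\to0$. This proves the first assertion.

For the second, apply the first with $\Sigma=[-1,1]$, $V=0$ and $w=\min(\sigma',A)$. The kernel $K_n(x,x)$ decreases when the measure increases. Letting $A\to\infty$ through the integers gives
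$$\limsup_n\frac{K_n(x,x)}n\le\frac1{\pi\sigma'(x)\sqrt{1-x^2}}\qquad\text{almost everywhere.}$$
The matching lower bound for the liminf is the Máté–Nevai bound, which holds almost everywhere for every measure on $[-1,1]$; see [MNT] and [Si, §14]. ∎
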